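\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\MA}{M_{\rm AMP}}
\newcommand{\MSE}{{\rm MSE}_{\rm AMP}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Sum-of-squares needs linear degree to improve on\\ message passing in spiked tensor estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Approximate Message Passing (AMP) is conjectured to have the smallest error among efficient estimators of a spiked tensor. We prove a form of this conjecture for the sum-of-squares hierarchy, at the exact threshold and up to exponential size. For every order $p\ge2$, every prior with finite support and almost every noise level, we construct a pseudo-distribution of degree proportional to the dimension. It satisfies every sufficiently concentrated polynomial constraint of the Bayesian model, its mean has the error of AMP, and no function of it does better. The main tool is a comparison inequality for third moments of matrices. It proves positivity of pseudo-calibration without any loss in signal-to-noise ratio.
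\end{abstract}

\vspace{0.4cm}

Lesieur, Miolane, Lelarge, Krzakala and Zdeborov\'a \cite{source} computed the minimum mean-squared error (MMSE) of the spiked tensor model. They found a hard phase, in which the error of AMP is strictly larger, and conjectured that no polynomial algorithm improves on AMP there. A proof for all algorithms is beyond present complexity theory. This paper treats the sum-of-squares (SoS) hierarchy of semidefinite programs, which gives the best known guarantees for many planted problems. We show that the state in which AMP is trapped exists as a solution of the hierarchy, up to a level proportional to the dimension.

\section{The spiked tensor model}

Fix $p\ge2$, $\Delta>0$ and a probability distribution $P_X$ with finite support $\cX\subset\R$ and second moment $\Sigma_X$. The signal $X^0$ has law $\nu=P_X^{\otimes N}$, and the data are
\begin{equation}\label{model}
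Y_{i_1\dots i_p}=\frac{\sqrt{(p-1)!}}{N^{(p-1)/2}}\,x^0_{i_1}\cdots x^0_{i_p}+V_{i_1\dots i_p},\qquad i_1<\dots<i_p,
\end{equation}
with independent $V_{i_1\dots i_p}\sim\mathcal N(0,\Delta)$.

For $x\sim P_X$ and an independent $Z\sim\mathcal N(0,1)$, put $h=\gamma x+\sqrt\gamma Z$ and $\psi(\gamma)=\E[\E(x|h)^2]$. This function is $C^1$ on $[0,\infty)$, with $\psi'(\gamma)=\E[\Var(x|h)^2]$ \cite{gwsv}. The state evolution of AMP is the recursion $M\mapsto\psi(M^{p-1}/\Delta)$. From an infinitesimal amount of side information it reaches the fixed point
\begin{equation}\label{mamp}
\MA=\inf\{M>0:\ \psi(M^{p-1}/\Delta)<M\},\qquad \MSE=\Sigma_X-\MA .
\end{equation}
We use \eqref{mamp} as the definition of the AMP error. Write $\gamma_*=\MA^{p-1}/\Delta$. Our only assumption is that the fixed point is strictly stable:
\begin{equation}\label{stable}
\beta:=\frac{p-1}{\Delta}\,\MA^{p-2}\,\psi'(\gamma_*)<1 \qquad(\text{with }0^0=1).
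\end{equation}
One always has $\beta\le1$, and \eqref{stable} holds for almost every $\Delta$. Indeed, if $\MA>0$, equality makes $\Delta$ a critical value of $\gamma\mapsto\psi(\gamma)^{p-1}/\gamma$, and critical values form a null set. If $\MA=0$, equality requires $p=2$ and $\Delta=\Sigma_X^2$.

\section{Related work and summary of results}

The sharpest published evidence for the conjecture concerns polynomial estimators in the matrix case $p=2$. Montanari and Wein \cite{mw} showed that constant degree does not beat AMP. Sohn and Wein \cite{sw} reached the spectral threshold at degree $N^\delta$. Optimality of AMP was extended to degree $o(N^{1/60})$ by Li \cite{li} and, under a stability condition, to degree $o(N)$ by Fu, Jones, Sohn and Wein \cite{fjsw}. A lower bound for polynomials does not by itself give one for SoS, whose solutions are not polynomials of the data.

SoS lower bounds of linear degree are classical for sparse constraint satisfaction problems \cite{gri,kmow}; see also \cite{kl} on general semidefinite relaxations of such problems. For dense Gaussian models, the published bounds reach a small power of $N$. This is so for tensor PCA with a centered prior, a polynomial factor below the algorithmic threshold \cite{hkprss,pr}, and for the Sherrington--Kirkpatrick model \cite{gjjpr}. These bounds concern certification on pure noise. They do not determine an estimation error or the threshold $\Delta_{\rm Alg}$. The local statistics hierarchy of \cite{bmr} does reach a sharp threshold, for block models, at degree two in the unknown. In the other direction, semidefinite programs with such constraints can simulate AMP \cite{is}.

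\medskip
\noindent{\bf Summary of results:}
\begin{enumerate}[label=(\Alph*),noitemsep]
\item Under \eqref{stable}, there is a pseudo-distribution of degree $\Omega(N)$ that mimics the posterior of the observed instance but knows no more than AMP (Theorem~\ref{main}).
\item Consequently, SoS programs of this degree built from valid constraints cannot guarantee or certify an error below $\MSE$ (Theorem~\ref{program}). The order of the degree is optimal, since the hierarchy is exact at degree $O(N)$.
\item In any Gaussian additive model, positivity of pseudo-calibration follows from an overlap estimate for three replicas (Theorem~\ref{positivity}).
\end{enumerate}

Several ideas come from earlier work. Pseudo-calibration is due to \cite{bhkkmp}. Conditioning on the iterates of an algorithm goes back to \cite{bolt,bm}. Low-degree norms are expressed through overlaps, and restricted to small overlaps, in \cite{kwb,fp}. Lemma~\ref{cubic} can be read as a dual form of approximating a positive matrix function by low-degree squares, which is the strategy of \cite{lrs}. Its matrix $H$ is a Hankel form on Fock space, as studied in \cite{jpr}.

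\section{Sum-of-squares relaxations}

A \emph{pseudo-distribution of degree $2D$} is a signed measure on $\cX^N$ of total mass one whose integral $\pE$ satisfies $\pE\, h^2\ge0$ for all polynomials $h$ of degree at most $D$. The constraints $x_i\in\cX$ thus hold exactly. For $D\ge(|\cX|-1)N$ it is a probability measure.

Given polynomials $f_a(x,Y)$, consider the semidefinite program
\begin{equation}\label{sos}
\text{find $\pE$ of degree $2D$ such that }\ \pE\, f_a(x,Y)^2\le1\ \text{ for all }a .
\end{equation}
Here $\pE$ acts on $x$ and $Y$ is the observed tensor. Typically $f_a=(F_a-\E F_a(X^0,Y))/\delta_a$, for a statistic $F_a$ and a tolerance $\delta_a$. One may take for $F_a$ the normalized likelihood, an empirical moment of $x$, or the overlap of $x$ with a polynomial AMP iterate. A lower bound should hold for all such choices at once.

We say that $f$ has degree $d$ if its degrees in $x$ and in $Y$ are both at most $d$. For a constant $C$, put
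\[
\Gamma(d)=\Big(C+\frac{C\log^{10}N}{d}\Big)^{2d}.
\]
This factor is polylogarithmic for bounded $d$, and is $e^{O(d)}$ for $d\ge\log^{10}N$. A family $(f_a)$ of degrees $1\le d_a\le D$ is \emph{valid} if
\[
\sum_a\Gamma(d_a)\,\E f_a(X^0,Y)^2\to0 .
\]
For example, take finitely many statistics of bounded degree with variances $O(N^{-b})$, $b>0$. They give a valid family for any tolerances $\delta_a\ge N^{-b/3}$.

\section{Rigorous results}

Constants $c,C,c_0,C_0,\dots$ depend only on $p,P_X,\Delta$, and $N$ is large. Within proofs, $C$ may change from line to line. We write $|\cdot|$ for the Euclidean or Frobenius norm and $\exp_k(y)=\sum_{j\le k}y^j/j!$.

\begin{theorem}[A pseudo-posterior at the AMP fixed point]\label{main}
Assume \eqref{stable}. There are $c,C>0$ such that the following holds with $D=\lfloor cN\rfloor$. On an extension of the probability space of $(X^0,Y)$, there are a random pseudo-distribution $\pE$ of degree $2D$ and an event $\cG$ with $\mathbb P(\cG)\to1$ such that:
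\begin{enumerate}[label=(\roman*),noitemsep]
\item for every polynomial $f$ of degree $1\le d\le D$,
\[
\E\big[\mathbf 1_{\cG}\,\pE f(x,Y)^2\big]\le\Gamma(d)\,\E f(X^0,Y)^2 ;
\]
\item $|\pE x|^2/N\to\MA$ and $|\pE x-X^0|^2/N\to\MSE$ in probability;
\item every unit vector $\hat u$ that is a function of $\pE$ satisfies $\limsup_N\E\langle\hat u,X^0\rangle^2/N\le\MA$.
\end{enumerate}
\end{theorem}

Statement (iii) is insensitive to the sign of $X^0$, so it remains meaningful for symmetric models.

\begin{theorem}[SoS does not improve on AMP]\label{program}
Assume \eqref{stable}, let $c,C,D$ be as above, and let $(f_a)$ be a valid family.
\begin{enumerate}[label=(\alph*),noitemsep]
\item With probability tending to one, $\pE$ is feasible for \eqref{sos}. Every estimator computed from $\pE$ has mean-squared error at least $\MSE-o(1)$.
\item Let $\hat x(Y)$ be any estimator, of any complexity, and let $\rho<\MSE$. With probability tending to one, there is no identity on $\cX^N$ of the form
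\[
\rho-\tfrac1N|x-\hat x|^2=\sum_jh_j(x)^2+\sum_a\lambda_a\big(1-f_a(x,Y)^2\big),\qquad\deg h_j\le D,\quad\lambda_a\ge0,
\]
even if $h_j$ and $\lambda_a$ depend arbitrarily on $Y$.
\end{enumerate}
\end{theorem}

\begin{proof}
Feasibility follows from (i) and Markov's inequality. The error bound follows from (iii) and $|X^0-\hat x|^2\ge|X^0|^2-\langle\hat u,X^0\rangle^2$, where $\hat u$ is the direction of $\hat x$. Applying (i) to $|x|^2/N-\Sigma_X$ gives $\pE|x|^2/N\to\Sigma_X$ in probability. By (ii),
\[
\pE|x-\hat x|^2\ge\pE|x|^2-|\pE x|^2=N(\MSE+o_{\mathbb P}(1)).
\]
So $\pE$ is negative on the left side of the identity in (b) and nonnegative on the right side.
\end{proof}

Positivity of $\pE$ comes from a general statement. Let $\mu$ be a probability measure on a finite set, let $s(x)\in\R^n$, and let $g$ be a standard Gaussian vector in $\R^n$. For an integer $\tau$, the pseudo-calibrated functional is
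\begin{equation}\label{Lambda}
\Lambda_g[F]=\E_{x\sim\mu}\Big[F(x)\sum_{|\alpha|\le\tau}\frac{s(x)^\alpha\He_\alpha(g)}{\alpha!}\Big],
\end{equation}
where $\alpha\in\mathbb N^n$ and $\He_\alpha$ are the monic Hermite polynomials. The untruncated sum is the likelihood ratio of the shift by $s(x)$. Hence, if $F(x,g)$ has degree at most $\tau$ in $g$,
\begin{equation}\label{calib}
\E_g\Lambda_g[F(\cdot,g)]=\E_{x\sim\mu}\E_gF(x,g+s(x)).
\end{equation}
For independent $x^1,x^2,x^3\sim\mu$, put $r_{ij}=\langle s(x^i),s(x^j)\rangle$. We write $A=A_+-A_-$ for the positive and negative parts of a symmetric matrix.

\begin{theorem}[Positivity from three replicas]\label{positivity}
Let $v(x)$ be any finite-dimensional vector of features with $|v(x)|\le R$. Put $\varepsilon(g)=\|(\Lambda_g[vv^\top])_-\|_{\rm op}$ and $w_k=\E|r_{12}r_{23}r_{31}|^k/(k!)^3$. Then
\[
(\E\varepsilon^3)^{1/3}\le R^2\sum_{k+l\le\tau,\ \max(k,l)>\tau/2}(w_kw_l)^{1/6}.
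\]
\end{theorem}

The number three matters. A bound through Frobenius norms would involve $r_{12}r_{21}$, which counts one overlap twice and loses a factor two in $\Delta$. The three overlaps of a triangle are uncorrelated, and they give exactly \eqref{stable}.

We first prove Theorem~\ref{positivity}. We then reveal the information available to AMP, estimate $w_k$ for what remains, and deduce Theorem~\ref{main}.

\subsection{An interpolation for the negative part}

\begin{lemma}[Cubic comparison]\label{cubic}
Let $(B_\alpha)_{\alpha\in\mathbb N^n}$ be real symmetric matrices of the same size, with $B_\alpha=0$ for $|\alpha|>\tau$. Define
\[
A(g)=\sum_\alpha\frac{B_\alpha\He_\alpha(g)}{\alpha!},\qquad H=\Big(\frac{B_{\alpha+\zeta}}{\sqrt{\alpha!\,\zeta!}}\Big)_{|\alpha|,|\zeta|\le\tau}.
\]
Then $\E\tr A(g)_-^3\le\tr H_-^3$.
\end{lemma}

\begin{proof}
After changing the sign of every $B_\alpha$, it suffices to treat positive parts. Let $\varphi(\ell)=\ell_+^3$, which is $C^2$. Define the matrix polynomial
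\[
P_z(y)=e^{-z\nabla^2/2}\sum_\alpha B_\alpha y^\alpha/\alpha!,
\]
so that $P_1=A$ and $\partial^\alpha P_0(0)=B_\alpha$. Let $W=W(t,z,y)$ be the symmetric matrix with blocks
\[
W_{\alpha\zeta}=\frac{t^{|\alpha+\zeta|/2}}{\sqrt{\alpha!\,\zeta!}}\,\partial^{\alpha+\zeta}P_z(y),\qquad|\alpha|,|\zeta|\le\tau,
\]
and put $\Phi(t,z)=\E\tr\varphi(W(t,z,\sqrt z\,g))$. Then $\Phi(0,1)=\E\tr A_+^3$ and $\Phi(1,0)=\tr H_+^3$. We show that $\partial_t\Phi\ge\partial_z\Phi$ for $t,z>0$. This makes $t\mapsto\Phi(t,1-t)$ nondecreasing and proves the lemma.

Let $W^i=\partial W/\partial y_i$. Denote by $\ell_j$ the eigenvalues of $W$, and by $W^i_{jk}$ the entries of $W^i$ in an eigenbasis of $W$. The second derivative of $\tr\varphi$ at $W$ in the direction $W^i$ is $\sum_{j,k}\varphi'[\ell_j,\ell_k](W^i_{jk})^2$, where $\varphi'[\cdot,\cdot]$ is the divided difference of $\varphi'$. (This is immediate for polynomials and extends by $C^2$ approximation.) Since $\partial_zW=-\frac12\nabla^2W$, the terms containing $\tr(\varphi'(W)\nabla^2W)$ cancel in the Gaussian heat equation. This leaves
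\begin{equation}\label{dz}
\partial_z\Phi=\frac12\,\E\sum_{i,j,k}\varphi'[\ell_j,\ell_k]\,(W^i_{jk})^2 .
\end{equation}

Let $a_i$ be the block matrix whose only nonzero blocks are $(a_i)_{\alpha,\alpha+e_i}=\sqrt{\alpha_i+1}\,I$. Then $\mathsf N=\sum_ia_i^\top a_i$ is diagonal, with blocks $|\alpha|I$. By the definition of $W$,
\[
a_iW=\sqrt t\,W^i,\qquad W\mathsf NW=t\sum_i(W^i)^2,\qquad\partial_tW=\frac{\mathsf NW+W\mathsf N}{2t}.
\]
The first identity also holds in the rows $|\alpha|=\tau$, where both sides vanish. Using $\varphi'(W)W=3WW_+W$, we obtain
\begin{equation}\label{dt}
\partial_t\Phi=\frac3t\,\E\tr(W_+W\mathsf NW)=\frac32\,\E\sum_{i,j,k}\big((\ell_j)_++(\ell_k)_+\big)(W^i_{jk})^2 .
\end{equation}
Finally, for $\ell\ne\ell'$,
\[
\varphi'[\ell,\ell']=3(\ell_++\ell'_+)\,\frac{\ell_+-\ell'_+}{\ell-\ell'}\le3(\ell_++\ell'_+),
\]
and equality holds for $\ell=\ell'$. So \eqref{dt} is at least \eqref{dz}.
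\end{proof}

\begin{proof}[Proof of Theorem~\ref{positivity}]
Apply Lemma~\ref{cubic} with $B_\alpha=\E_\mu[s^\alpha vv^\top]$ for $|\alpha|\le\tau$, so that $A(g)=\Lambda_g[vv^\top]$. Put
\[
\phi_k(x)=\big(s(x)^\alpha v(x)/\sqrt{\alpha!}\big)_{|\alpha|=k},\qquad K_{kl}=\E_\mu[\phi_k\phi_l^\top].
\]
Grouped by degree, the blocks of $H$ are $K_{kl}$ for $k+l\le\tau$, and zero otherwise.

Let $H^0$ keep only the blocks with $k,l\le\tau/2$. It is a Gram matrix, so $H\succeq H-H^0$. Write $\|\cdot\|_3$ for the Schatten norm. Monotonicity of eigenvalues gives
\[
\|H_-\|_3\le\|H-H^0\|_3\le\sum_{k+l\le\tau,\ \max(k,l)>\tau/2}\|K_{kl}\|_3 .
\]
H\"older's inequality for Schatten norms gives $\|K_{kl}\|_3^2\le\|K_{kk}\|_3\|K_{ll}\|_3$. Since $\langle\phi_k(x^i),\phi_k(x^j)\rangle=r_{ij}^k\langle v(x^i),v(x^j)\rangle/k!$, we also have $\tr K_{kk}^3\le R^6w_k$. The result follows from $\varepsilon^3\le\tr A_-^3$.
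\end{proof}

\subsection{Revealing the AMP fixed point}

We enlarge the data by independent observations of the entries with repeated indices. In the space of symmetric tensors with the Frobenius product, the data become
\[
\bY=\kappa\,(X^0)^{\otimes p}+\mathbf g,\qquad\kappa^2=\frac1{p\Delta N^{p-1}},
\]
with $\mathbf g$ standard Gaussian. The orthonormal coordinates of $\bY$ with distinct indices are those of $Y/\sqrt\Delta$. It therefore suffices to prove Theorem~\ref{main} for $\bY$.

\begin{lemma}\label{reveal}
On an extension of the probability space there is a $\sigma$-field $\cF$, with three $\cF$-measurable objects: an orthogonal projection $\Pi$ on symmetric tensors, a vector $m$ with $\langle X^0-m,m\rangle=0$, and a product measure $\pi$ on $\cX^N$ with mean $\bar m$. Let $\mu$ be the law of $X^0$ given $\cF$, and put $s(x)=(I-\Pi)\kappa x^{\otimes p}$.
\begin{enumerate}[label=(\alph*),noitemsep]
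\item The tensor $\hat Y=\Pi\bY$ is $\cF$-measurable, and $\bY=\hat Y+s(X^0)+g$. Given $\cF$, the vector $g$ is standard Gaussian in $\ker\Pi$ and independent of $X^0$.
\end{enumerate}
Moreover, the following hold uniformly on an event $\cG_0\in\cF$ whose probability tends to one.
\begin{enumerate}[label=(\alph*),noitemsep,resume]
\item $\mu\le e^{C\log^3N}\pi$, \ $|m|^2/N=\MA+o(1)$, and $\frac1N\sum_i\Var_\pi(x_i)^2=\psi'(\gamma_*)+o(1)$.
\item For $x,x'$ in the support of $\mu$, put $u=\langle x-m,x'-m\rangle/\sqrt N$ and $\bar u=\langle x-\bar m,x'-\bar m\rangle/\sqrt N$. Then $|u-\bar u|\le1$, and
\[
\Big|\langle s(x),s(x')\rangle-\frac{p-1}{2\Delta}\Big(\frac{|m|^2}N\Big)^{p-2}u^2\Big|\le C|u|\log^4N+C\frac{|u|^3}{\sqrt N}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A deterministic schedule.} Let $\Psi=\psi^{p-1}/\Delta$. It is nondecreasing, with $\Psi(\gamma)\ge\gamma$ on $[0,\gamma_*]$, $\Psi(\gamma_*)=\gamma_*$ and $\Psi'(\gamma_*)=\beta$. Put $T=\lceil\log^2N\rceil$, $\sigma=1/\log N$ and $\eta=T^2/\sqrt N$. Define
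\[
\gamma_0=\sigma,\qquad\gamma_{t+1}=\sigma+\Psi(\gamma_t)+(t+1)\eta\qquad(0\le t\le T).
\]
The increments are $\delta_0=\gamma_0$, $\delta_1=\Psi(\gamma_0)+\eta$, and $\delta_{t+1}=\Psi(\gamma_t)-\Psi(\gamma_{t-1})+\eta$ for $t\ge1$. They are all positive.

Choose $\beta'<1$ with $\Psi'\le\beta'$ near $\gamma_*$. Since $(T+1)\eta\le\sigma$, induction gives $\gamma_t\le\gamma_*+2\sigma/(1-\beta')$. As long as $\gamma_t\le\gamma_*$, we have $\delta_{t+1}\ge\sigma$. So the sequence passes $\gamma_*$ within $O(\log N)$ steps, after which $\delta_{t+1}\le\beta'\delta_t+\eta$. Hence
\begin{equation}\label{schedule}
\gamma_T\to\gamma_*,\qquad\delta_{T+1}\le C\eta .
\end{equation}

\emph{A scalar channel.} Consider vectors $h_0,\dots,h_T$ whose increments $h_t-h_{t-1}$, with $h_{-1}=0$, are independent $\mathcal N(\delta_tX^0,\delta_tI)$ given $X^0$. Given $h_0,\dots,h_t$, the signal has the product law
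\[
\pi_t(dx)\propto e^{\langle h_t,x\rangle-\gamma_t|x|^2/2}\,\nu(dx).
\]
Let $\bar m_t$ be its mean, and let $q_t$ be $\bar m_t$ rounded to the grid $N^{-1}\mathbb Z^N$. Define
\[
E_t={\rm span}(q_0,\dots,q_t),\quad m_t=P_{E_t}X^0,\quad M_t=|m_t|^2/N,\quad\rho_t=(M_t^{p-1}-M_{t-1}^{p-1})/\Delta,
\]
where $P_{E_t}$ is the orthogonal projection, $E_{-1}=\{0\}$ and $m_{-1}=0$.

Under $\pi_t$ the coordinates of $X^0-\bar m_t$ are independent, bounded and centered. So $\E|P_{E_t}(X^0-\bar m_t)|^2\le C(t+1)$. Also, $|\bar m_t|^2/N$ is an average of bounded i.i.d.\ variables with mean $\psi(\gamma_t)$, and $\bar m_t$ is within $N^{-1/2}$ of $E_t$. By the inequalities of Markov and Chebyshev, with probability $1-O(1/T)$ we have, for all $t\le T$,
\begin{equation}\label{lln}
|m_t-\bar m_t|\le2T^{3/2},\qquad|M_t-\psi(\gamma_t)|\le CT^{3/2}/\sqrt N,\qquad\text{and thus }\ 0\le\rho_t\le\delta_{t+1}.
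\end{equation}

Because $\cX$ is finite and $q_t$ lies on a grid, $J_t=\langle q_t,X^0\rangle$ takes at most $N^C$ values. Given $h_0,\dots,h_T$, the values of $J_0,\dots,J_T$ therefore split $\cX^N$ into at most $N^{C(T+1)}$ cells. With probability at least $1-1/N$, the cell $\mathcal C$ containing $X^0$ satisfies
\begin{equation}\label{cell}
\pi_T(\mathcal C)\ge N^{-C(T+1)-1}.
\end{equation}

\emph{Realizing the channel from the tensor.} For a subspace $E$, symmetric tensors decompose orthogonally as $\bigoplus_j\Sym^{p-j}(E)\otimes\Sym^j(E^\perp)$. The $j$-th component of $x^{\otimes p}$ is
\[
\tbinom pj^{1/2}(P_Ex)^{\otimes(p-j)}\otimes(P_{E^\perp}x)^{\otimes j}.
\]
Let $\Pi_t$ project onto $\Sym^p(E_t)\oplus\big(\Sym^{p-1}(E_{t-1})\otimes E_t^\perp\big)$. These subspaces increase with $t$.

Start by revealing $h_0$, generated with new noise, then $J_0$ and $\Pi_0\bY$. Suppose that $h_0,\dots,h_t$, $J_0,\dots,J_t$ and $\Pi_t\bY$ have been revealed, with $t<T$. Then $m_t$, $m_{t-1}$ and $\rho_t$ are known. If $\rho_t\le\delta_{t+1}$, proceed as follows.
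\begin{enumerate}[noitemsep]
\item Reveal the component of $\bY$ in $\big(\Sym^{p-1}(E_t)\ominus\Sym^{p-1}(E_{t-1})\big)\otimes E_t^\perp$. Its signal is
\[
\kappa\sqrt p\,\big(m_t^{\otimes(p-1)}-m_{t-1}^{\otimes(p-1)}\big)\otimes P_{E_t^\perp}X^0 .
\]
So it consists of a vector $\sqrt{\rho_t}\,P_{E_t^\perp}X^0+\text{white noise}$, together with independent noise.
\item Reveal new Gaussian observations of $X^0$, with signal-to-noise ratio $\delta_{t+1}-\rho_t$ on $E_t^\perp$ and $\delta_{t+1}$ on $E_t$. Multiply each observation of steps 1 and 2 by the square root of its ratio, and call the sum $h_{t+1}-h_t$.
\item Reveal $J_{t+1}$ and the rest of $\Pi_{t+1}\bY$. This rest lies in $\Sym^p(E_{t+1})$, so its signal depends only on $m_{t+1}$.
\end{enumerate}
If $\rho_t>\delta_{t+1}$, stop revealing the tensor, generate all later increments of $h$ with new noise, and reveal them and the later $J$'s.

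Each revealed subspace is determined by the past and is orthogonal to the earlier ones. Its noise is therefore fresh. This shows that $(h_t)$ has the law described above. It also gives (a), with $\cF$ generated by everything revealed and $\Pi$ the last projection used.

The likelihood of the revealed data vanishes for $x\notin\mathcal C$. On $\mathcal C$ it is proportional to $e^{\langle h_T,x\rangle-\gamma_T|x|^2/2}$. Thus $\mu=\pi_T(\,\cdot\,|\,\mathcal C)$. Take $\pi=\pi_T$ and $m=m_T$. Let $\cG_0$ be the event on which \eqref{lln} and \eqref{cell} hold, and $\frac1N\sum_i\Var_\pi(x_i)^2$ is within $N^{-1/4}$ of its mean $\psi'(\gamma_T)$. On this event $\Pi=\Pi_T$, and (b) follows from \eqref{schedule}.

\emph{The residual overlap.} For $x,x'\in\mathcal C$, the vectors $x-m$ and $x'-m$ lie in $E_T^\perp$. Since $\bar m$ is within $N^{-1/2}$ of $E_T$,
\[
\sqrt N\,|u-\bar u|\le|m-\bar m|^2+C\le CT^3 .
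\]
Subtracting the revealed components from $\kappa^2\langle x,x'\rangle^p$ gives
\[
\langle s(x),s(x')\rangle=\frac N{p\Delta}\Big[\Big(M_T+\frac u{\sqrt N}\Big)^p-M_T^p-pM_{T-1}^{p-1}\frac u{\sqrt N}\Big].
\]
The coefficient of $u$ is $\sqrt N\rho_T\le CT^2$. As $|u|\le C\sqrt N$, the binomial expansion proves (c).
\end{proof}

\subsection{Overlaps of three replicas}

From now on we work on $\cG_0$, conditionally on $\cF$, with the measure $\mu$ and the map $s$ of Lemma~\ref{reveal}. Put $L=\log^9N$. Write $u_{ij}$ and $\bar u_{ij}$ for the overlaps of the replicas $x^i$ and $x^j$.

\begin{lemma}\label{three}
There are constants $\lambda>1$, $c_0>0$ and a set $\cA$ of triples such that $\mu^{\otimes3}(\cA^c)\le e^{-c_0N}$ and
\[
\E_{\mu^{\otimes3}}\Big[\mathbf 1_{\cA}\exp\big(\lambda(|r_{12}|+|r_{23}|+|r_{31}|)+c_0u_{12}^2\big)\Big]\le e^L .
\]
\end{lemma}

\begin{proof}
By \eqref{stable}, we can choose $\lambda>1$, $b>\lambda(p-1)\MA^{p-2}/\Delta$ and $b'>\psi'(\gamma_*)$ with $bb'<1$. Let $U=(\bar u_{12},\bar u_{23},\bar u_{31})$.

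Under $\pi^{\otimes3}$, the vector $\sqrt N\,U$ is a sum of $N$ independent, bounded, centered vectors. Its three coordinates are uncorrelated, because each product of two of them contains a replica that appears only once. So the covariance of $U$ is $(\psi'(\gamma_*)+o(1))I_3$. Apply Bernstein's inequality along a sufficiently fine finite net of directions in $\R^3$. For a small constant $\delta>0$, this gives
\[
\pi^{\otimes3}(|U|\ge y)\le Ce^{-y^2/(2b')},\qquad0\le y\le\delta\sqrt N .
\]
Let $\cA=\{|U|\le\delta\sqrt N\}$. Then $\pi^{\otimes3}(\cA^c)\le Ce^{-\delta^2N/(2b')}$ and, since $bb'<1$,
\[
\E_{\pi^{\otimes3}}[\mathbf 1_{\cA}\,e^{b|U|^2/2}]\le C .
\]
If $\delta$ and $c_0$ are small, Lemma~\ref{reveal}(b,c) bounds the exponent in the statement by $b|U|^2/2+C\log^8N$, for triples in $\cA$ and in the support of $\mu^{\otimes3}$. Passing from $\pi^{\otimes3}$ to $\mu^{\otimes3}$ costs a factor $e^{C\log^3N}$.
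\end{proof}

Fix $C_0\ge1$ with $4\kappa^2|x|^{2p}\le C_0N$ on $\cX^N$. In particular $|r_{ij}|\le C_0N$. For $1\le k\le C_0N$ we have
\begin{equation}\label{expk}
\exp_k(C_0N)\le(eC_0N/k)^k .
\end{equation}
We can therefore choose $c_1>0$ so that $\tau=\lfloor c_1N\rfloor$ satisfies $\lambda^{3\tau}\exp_\tau(C_0N)^3\le e^{c_0N/2}$. Now split expectations over $\cA$ and $\cA^c$. For $k\le\tau$ and $\theta\ge1$, Lemma~\ref{three} gives
\begin{equation}\label{wk}
w_k\le2e^L\lambda^{-3k},\qquad\E\exp_k(|r_{12}|)\le\theta^ke^{L/\theta}+1 .
\end{equation}
The first bound uses $y^k/k!\le\lambda^{-k}e^{\lambda y}$. The second uses $\exp_k(y)\le\theta^ke^{y/\theta}$ and Jensen's inequality.

\subsection{Constructing the pseudo-posterior}

We use two standard facts about the standard Gaussian measure. Hypercontractivity states that $\|F\|_4^2\le3^d\|F\|_2^2$ for polynomials of degree $d$ \cite{janson}. Talagrand's inequality states that a law with relative entropy $\mathcal H$ can be coupled to the Gaussian at mean squared distance at most $2\mathcal H$ \cite{tal}.

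\begin{lemma}\label{shift}
Let $F$ be a sum of squares of polynomials of degree at most $d$ in a standard Gaussian vector $g$. Let $S,S'$ be bounded i.i.d.\ vectors, independent of $g$. Then $\|F\|_2\le3^d\,\E F(g)$, and
\[
\E F(g+S)\le3^d\big(\E\exp_{2d}\langle S,S'\rangle\big)^{1/2}\,\E F(g).
\]
\end{lemma}

\begin{proof}
The first bound is hypercontractivity applied to each square. For the second, $\E F(g+S)$ is the inner product of $F$ with $\sum_{|\alpha|\le2d}\E[S^\alpha]\He_\alpha/\alpha!$. The squared norm of this polynomial is $\E\exp_{2d}\langle S,S'\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Outside $\cG_0$, let $\pE$ be the prior $\nu$. On $\cG_0$ we construct it in two steps.

\emph{Positivity.} Let $v(x)$ list the orthonormal product basis, in $L^2(\nu)$, of the polynomials of degree at most $D$. It has at most $\binom{N+D}D$ elements, each bounded by $C^D$. So we may take $R^2=(CN/D)^D$. Define $\Lambda_g$ by \eqref{Lambda}, on the space $\ker\Pi$. Theorem~\ref{positivity} and \eqref{wk} give
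\begin{equation}\label{eps}
(\E\varepsilon^3)^{1/3}\le2(\tau+1)^2R^2e^L\lambda^{-\tau/4}\le e^{-c_2N}.
\end{equation}
Here $c_2=c_1(\log\lambda)/8$, and $c$ is small enough. We also take $c$ so small that $2D\le\tau$ and, by \eqref{expk},
\begin{equation}\label{smallc}
9^D\exp_{2D}(C_0N)^{1/2}\le e^{c_2N}.
\end{equation}
Since $\E_\nu[vv^\top]=I$, the functional $\Lambda_g+\varepsilon(g)\E_\nu$ is nonnegative on squares of polynomials of degree at most $D$, for every $g$.

\emph{Normalization.} The total mass $Z(g)=\Lambda_g[1]+\varepsilon(g)$ is nonnegative, and $\E Z=1+\E\varepsilon\ge1$. By \eqref{wk},
\[
\E\Lambda_g[1]^2=\E\exp_\tau(r_{12})\le e^L+1 .
\]
So the law with Gaussian density $Z/\E Z$ has relative entropy at most $\log\E Z^2\le2L$.

Now let $g$ be the true residual noise of Lemma~\ref{reveal}(a). Talagrand's inequality gives a vector $g'$ with the law above and $\E|g-g'|^2\le4L$. We take the coordinate-by-coordinate coupling of \cite{tal}, so that $g'$ is a measurable function of $g$ and $\cF$. Define
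\[
\pE=\frac{\Lambda_{g'}+\varepsilon(g')\,\E_\nu}{Z(g')},\qquad\cG=\cG_0\cap\{|g-g'|^2\le\log^{10}N\}.
\]
Then $\pE$ is a pseudo-distribution of degree $2D$, and $\mathbb P(\cG)\to1$. \emph{Given $\cF$, it is independent of $X^0$.}

Let $F(x,g)$ be a sum of squares of polynomials of degree at most $D$. The density of $g'$ cancels the denominator of $\pE$, so \eqref{calib} gives
\begin{equation}\label{decoy}
\E_{g'}\pE F(x,g')\le\E_{x\sim\mu}\E_gF(x,g+s(x))+\E_g\big[\varepsilon(g)\,\E_{x\sim\nu}F(x,g)\big].
\end{equation}

\emph{Proof of (i).} Let $f$ have degree $d\le D$, and put $\theta=1+\log^{10}N/d$. Define
\[
f^*(x,y)=\sum_\alpha\theta^{|\alpha|}\big(\partial_y^\alpha f(x,y)\big)^2/\alpha! .
\]
Expand $f$ in Hermite polynomials of the noise $\mathbf g$, for fixed $X^0$. Passing from $f^2$ to $f^*$ multiplies the contribution of degree $k$ by $(1+\theta)^k$. Hence
\begin{equation}\label{fstar}
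\E f^*(X^0,\bY)\le(1+\theta)^d\,\E f(X^0,\bY)^2 .
\end{equation}
Taylor's formula and the Cauchy--Schwarz inequality, which is valid for $\pE$, give
\[
\pE f(x,y+y')^2\le e^{|y'|^2/\theta}\,\pE f^*(x,y).
\]
With $y'=g-g'$, we obtain on $\cG$
\[
\pE f(x,\bY)^2\le e^d\,\pE f^*\big(x,\hat Y+s(X^0)+g'\big).
\]
The right side is nonnegative, so we may drop the condition on $|g-g'|$. We then apply \eqref{decoy} for fixed $\cF$ and $X^0$, and average. This yields
\[
\E[\mathbf 1_{\cG}\,\pE f(x,\bY)^2]\le e^d(I_1+I_2),
\]
where
\begin{align*}
I_1&=\E\big[\mathbf 1_{\cG_0}\E_{x\sim\mu}f^*\big(x,\hat Y+s(x)+g+s(X^0)\big)\big],\\
I_2&=\E\big[\mathbf 1_{\cG_0}\,\varepsilon(g)\,\E_{x\sim\nu}f^*(x,\bY)\big].
\end{align*}

In $I_1$, condition on $\cF$ and $x$, and remove the shift $s(X^0)$ by Lemma~\ref{shift}. By \eqref{wk} and $L/\theta\le d$, this costs a factor at most $3^d(\theta^{2d}e^d+1)^{1/2}\le(C\theta)^d$. The remaining pair $(x,\hat Y+s(x)+g)$ has the law of $(X^0,\bY)$ given $\cF$. Therefore
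\[
I_1\le(C\theta)^d\,\E f^*(X^0,\bY).
\]

In $I_2$, use the Cauchy--Schwarz inequality in $g$, then \eqref{eps} and the first bound of Lemma~\ref{shift}. This gives $I_2\le3^de^{-c_2N}\E f^*(x,\bY)$, with $x\sim\nu$ independent of $\bY$. Given $x$ and $X^0$, the tensor $\bY$ is $\kappa x^{\otimes p}+\mathbf g$ shifted by a fixed tensor of squared norm at most $C_0N$. Lemma~\ref{shift} and \eqref{smallc} then give
\[
I_2\le\E f^*(X^0,\bY).
\]
Together with \eqref{fstar}, these bounds prove (i).

\emph{Proof of (ii).} Let $\xi=x-m$, and let $k\in[L,2L]$ be a power of two. Repeated use of Cauchy--Schwarz gives $(\pE\langle e,\xi\rangle)^k\le\pE\langle e,\xi\rangle^k$ for each unit vector $e$. Hence $|\pE\xi|^k\le|\pE\xi^{\otimes k}|$. The density of $g'$ again cancels the denominator, so
\[
\E_{g'}|\pE\xi|^k\le\E_g\big|\Lambda_g[\xi^{\otimes k}]\big|+(CN)^{k/2}\,\E\varepsilon .
\]
By orthogonality of Hermite polynomials, Lemma~\ref{three} and $u^k\le(k/c_0)^{k/2}e^{c_0u^2}$,
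\[
\E_g\big|\Lambda_g[\xi^{\otimes k}]\big|^2=N^{k/2}\,\E\big[u_{12}^k\exp_\tau(r_{12})\big]\le(kN/c_0)^{k/2}e^L+(CN)^ke^{-c_0N/2}.
\]
Thus $\E_{g'}|\pE\xi|^k\le(CkN)^{k/4}$, and $|\pE x-m|^2/N\to0$ in probability. Statement (ii) follows from $|m|^2/N\to\MA$ and $|X^0-m|^2=|X^0|^2-|m|^2$.

\emph{Proof of (iii).} Given $\cF$ and $g$, the vector $\hat u$ is fixed and $X^0\sim\mu$. On $\cG_0$, Lemma~\ref{three} and Jensen's inequality give $\E u_{12}^2\le CL$. Therefore
\[
\E_\mu\langle\hat u,\xi\rangle^2\le\big|\E_\mu\xi\xi^\top\big|=\big(N\,\E u_{12}^2\big)^{1/2}=o(N).
\]
Also $\langle\hat u,m\rangle^2\le|m|^2=N(\MA+o(1))$. The complement of $\cG_0$ contributes $o(N)$, since $P_X$ has bounded support.
\end{proof}

\section{Examples of phase transitions}

\subsection{Results for centered priors}

For $p\ge3$ and a centered prior, $\MA=0$ and $\beta=0$ at every $\Delta>0$. The program \eqref{sos} then has a solution of linear degree from which no correlation with the signal can be extracted.

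This is a failure of the relaxation, and not of the constraints. Take the Rademacher prior, and constrain only the correlation of $x^{\otimes p}$ with $Y$ to be close to its value at $X^0$. A union bound over $\{\pm1\}^N$ shows that, with high probability, every true solution satisfies
\[
(\langle x,X^0\rangle/N)^p\ge1-\sqrt{2p\Delta\log2}-o(1).
\]
For small $\Delta$ this determines the signal almost exactly, up to sign.

For $p=2$ and a centered prior, $\MA=0$ and $\beta=\Sigma_X^2/\Delta<1$ whenever $\Delta>\Sigma_X^2$. The same lower bound therefore holds all the way to the spectral threshold. This includes sparse priors of fixed density, for which estimation remains statistically possible beyond that threshold.

\subsection{Results for the Bernoulli prior}

For priors with nonzero mean, AMP has a nontrivial error and a positive threshold $\Delta_{\rm Alg}$. For $p=3$ and the Bernoulli prior of density $0.1$, the numerical values in \cite{source} place the hard phase between $\Delta_{\rm Alg}\approx3.74\cdot10^{-4}$ and $\Delta_{\rm IT}\approx5.77\cdot10^{-4}$. For $\Delta<\Delta_{\rm Alg}$, $\MSE$ equals the MMSE. For almost every $\Delta$ in the hard phase, however close to $\Delta_{\rm Alg}$, Theorem~\ref{program} shows that certifying any fixed improvement on $\MSE$ requires degree $\Omega(N)$. The semidefinite program then has exponential size.

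\subsection{Scope}

The theorems concern rank one, Gaussian noise and priors with finite support. Apart from $x_i\in\cX$, constraints are imposed on pseudo-moments, as in \eqref{sos}. The results exclude guarantees that hold for every feasible solution, and certificates of accuracy for any estimator. They do not exclude a procedure that selects a special feasible solution, or that uses $Y$ again when rounding, and whose success has no such certificate. The conjecture of \cite{source} for all polynomial-time algorithms remains open.

\end{document}
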